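\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ds}{\mathfrak s}
\newcommand{\sh}{2\sinh\left(\tfrac s2\right)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\allowdisplaybreaks

\title[Rank polynomials of strongly unimodal sequences]{Asymptotics and zeros of the rank polynomials of strongly unimodal sequences}
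\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_n(w)$ be the generating polynomial of the rank on strongly unimodal sequences of size $n$. Bringmann, Jennings-Shaffer, Mahlburg, and Rhoades proved that the rank is asymptotically normal, which describes $F_n$ at distance $O(n^{-1/4})$ from $w=1$. We prove an asymptotic formula for $F_n(w)$ at every complex $w\neq0,-1$, and we determine the limiting distribution of the zeros. For large $n$ all zeros lie in the open left half-plane, and no smaller sector contains them. The proportion of real zeros tends to $1-\sqrt{2/3}$. The remaining zeros are distributed along infinitely many explicit ovals through $w=-1$. Which ovals occur depends on the prime factors of $24n-1$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A central limit theorem for a combinatorial statistic describes its generating polynomial in a shrinking neighborhood of the point $1$. Cumulants, large deviations, and zeros depend on the polynomial further away. In this paper we study the rank of strongly unimodal sequences from this point of view, in the whole complex plane.

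\subsection{History}

A \emph{strongly unimodal sequence} of size $n$ is a list of positive integers $a_1<\dots<a_k>\dots>a_r$ with sum $n$. Its \emph{rank} is $r-2k+1$. Write $u(n)$ for the number of these sequences and $u(m,n)$ for the number with rank $m$. The \emph{rank polynomials} $F_n(w):=\sum_m u(m,n)w^m$ have the generating function \cite{BOPR}
\[
U(w;q):=\sum_{n\ge1}F_n(w)q^n=\sum_{n\ge0}(-wq)_n\left(-w^{-1}q\right)_nq^{n+1},
\]
where $(a)_n:=\prod_{0\le j<n}(1-aq^j)$. Throughout we put
\[
M:=\sqrt{2n}.
\]
We have $F_n(w)=F_n(w^{-1})$. The top exponent of $F_n$ is the largest $\mu$ with $\binom{\mu+2}{2}\le n$, so $M-\frac52<\mu<M-1$. Thus $F_n$ has $2\mu\sim2M$ zeros in $\C^*$.

Rhoades \cite{Rh} found the asymptotic expansion of $F_n(1)=u(n)$. Bryson, Ono, Pitman, and Rhoades \cite{BOPR} identified the numbers $F_n(\pm i)$ as the coefficients of a third order mock theta function. The closest predecessor of our work is the paper of Bringmann, Jennings-Shaffer, Mahlburg, and Rhoades. They proved \cite[Theorems 1.5 and 1.6]{BJMR} that, for fixed $m$ and $j$,
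\begin{equation}\label{E:BJMR}
u(m,n)\sim\frac{e^{\pi\sqrt{2n/3}}}{16\sqrt3\,n},\qquad
\frac1{u(n)}\sum_{r\in\Z}r^{2j}u(r,n)\sim(2j-1)!!\left(\frac{6n}{\pi^2}\right)^{\frac j2},
\end{equation}
and concluded that the rank is asymptotically normal. Zang \cite{Zang} later showed that $u(m,n)$ is unimodal in $m$. Zhou \cite{Zhou} obtained asymptotics, uniform in the rank, for the related strongly concave compositions.

Boyer and Goh \cite{BG} and Boyer and Parry \cite{BP} studied polynomials attached to partitions and plane partitions at complex arguments. They found that different roots of unity dominate the Circle Method in different regions, and that zeros collect along the borders. We follow this general plan. We are not aware of earlier results on the zeros of $F_n$.

\subsection{Asymptotic results}

We use the coordinate
\[
w=-e^s,\qquad s=x+iy.
\]
Since $F_n$ has real coefficients, it suffices to work in the strip $\cS:=\{0\le y\le\pi\}$. For positive integers $k<l\le2k$, put $Y=Y_{k,l}:=\frac\pi3(\frac1k+\frac1l)$ and let $\gamma_{k,l}$ be the cubic oval
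\begin{equation}\label{E:oval}
x^2=y\left(\frac{2\pi}{k+l}-y\right)\frac{2Y-2y}{3Y-2y},\qquad 0\le y\le Y.
\end{equation}
Its image $\Gamma_{k,l}$ in the $w$-plane is a closed curve through $-1$. Let $\cE$ be the union of the two compact regions bounded by $\Gamma_{1,2}$ and by its complex conjugate. The set $\cE$ lies in $\Re w\le0$. It meets the imaginary axis only at $\pm i$ and the real axis only at $-1$. All fractional powers below are principal.

\begin{theorem}\label{T:principal}
Uniformly on compact subsets of $\Omega:=\{z:|\Im z|<\pi,\ e^z\notin\cE\}$, we have
\[
F_n(e^z)=\frac{\left(z^2+\frac{\pi^2}3\right)^{\frac14}e^{M\sqrt{z^2+\pi^2/3}}}{4\sqrt{2\pi}\,M^{\frac32}\cosh\left(\frac z2\right)\cosh(z)}\left(1+O\left(n^{-\frac14}\right)\right).
\]
Every boundary point of $\Omega$ is a limit of zeros of $F_n(e^z)$, so $\Omega$ cannot be enlarged.
\end{theorem}

This sharpens both formulas in \eqref{E:BJMR}.

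\begin{corollary}\label{C:prob}
{\rm(i)} For fixed $j\ge1$, the $2j$-th cumulant of the rank of a uniformly random strongly unimodal sequence of size $n$ is
\[
\frac{d^{2j}}{dz^{2j}}\left[\sqrt{2n\left(z^2+\frac{\pi^2}3\right)}+\log\frac{(z^2+\pi^2/3)^{\frac14}}{\cosh(\frac z2)\cosh(z)}\right]_{z=0}+O\left(n^{-\frac14}\right).
\]
In particular, the variance is $\frac{\sqrt{6n}}\pi+\frac3{2\pi^2}-\frac54+O(n^{-1/4})$.

{\rm(ii)} Fix $\delta>0$. Uniformly for $|m|\le(1-\delta)\sqrt{2n}$, with $\beta:=\pi m/\sqrt{6n-3m^2}$,
\[
u(m,n)\sim\frac{e^{\pi\sqrt{(2n-m^2)/3}}}{8\sqrt3\,(2n-m^2)\cosh(\frac\beta2)\cosh(\beta)}.
\]
\end{corollary}

Inside $\cE$ the answer depends on the arithmetic of $n$. Define
\[
\cA_n:=\left\{k\in\N:\ p^2\nmid k\text{ for every prime }p\mid24n-1\text{ with }\left(\tfrac6p\right)=-1\right\}.
\]
For $k\in\N\cup\{-1\}$ put
\[
\phi_k(s):=\sqrt{\left(s-\frac{\pi i}k\right)^2+\frac{\pi^2}{3k^2}},\qquad\text{and let}\qquad
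\Phi_n(s):=\sup_{k\in\cA_n}\Re\phi_k(s).
\]
We call $k\in\cA_n\cup\{-1\}$ \emph{dominant} at $s$ if $\Re\phi_k(s)=\Phi_n(s)$. By Lemma \ref{L:phase} below, each $s\in\cS\setminus\{0\}$ has one or two dominant indices. With $\ds(h,k)$ the Dedekind sum, define for $k\in\N$
\begin{align*}
K_k(N)&:=\sum_{\substack{h\bmod k\\ \gcd(h,k)=1}}e^{-2\pi i\left(\ds(h,k)+\frac{Nh}k\right)},\\
B_{k,n}(w)&:=\frac1{1+w^{-2k}}\sum_{b=0}^{k-1}(-1)^bK_k\left(n+\tfrac{b(b+1)}2\right)w^{-2b-1},
\end{align*}
and put $B_{-1,n}:=-B_{1,n}$.

\begin{theorem}\label{T:general}
Let $s_0\in\cS\setminus\{0,\frac{\pi i}2\}$. Uniformly for $s\in\cS$ in a fixed neighborhood of $s_0$,
\[
F_n(-e^s)=\frac{i}{2\sqrt{2\pi}\,M^{\frac32}\sinh(\frac s2)}\left(\sum_kB_{k,n}(-e^s)\sqrt{\phi_k(s)}\,e^{M\phi_k(s)}+O\left(n^{-\frac14}e^{M\Phi_n(s)}\right)\right),
\]
where $k$ runs over the indices dominant at $s_0$. For these $k$, the rational function $B_{k,n}$ is not identically zero and has no pole at $-e^{s_0}$.
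\end{theorem}

The point $s=\frac{\pi i}2$, where $w=-i$, is covered by \eqref{E:neari} below.

\subsection{The zeros of the rank polynomials}

\begin{theorem}\label{T:zeros}
{\rm(i)} For all large $n$, every zero of $F_n$ has negative real part. The points $\pm i$ are limits of zeros.

{\rm(ii)} Fix a neighborhood of $\cE$. For all large $n$, every zero of $F_n$ outside it is real and simple.

{\rm(iii)} As $n\to\infty$, the proportion of zeros of $F_n$ that are real tends to
\[
1-\sqrt{\tfrac23}=0.1835\ldots.
\]
\end{theorem}

We write $\cA_n\to\cA$ if the indicator functions converge pointwise. Every sequence of integers $n\to\infty$ has a subsequence along which $\cA_n$ converges.

\begin{theorem}\label{T:measure}
Let $n\to\infty$ along a sequence with $\cA_n\to\cA$. Then the normalized counting measure of the zeros of $F_n$ converges weakly to a probability measure on $\C^*$. Its support consists of the negative real axis, the curves $\Gamma_{k,l}$ with $k<l$ consecutive elements of $\cA$, and their complex conjugates. The measure is $\frac1{4\pi}|d(\phi_1-\phi_{-1})|$ on the axis and $\frac1{4\pi}|d(\phi_k-\phi_l)|$ on $\Gamma_{k,l}$. The curve $\Gamma_{k,l}$ and its conjugate each have mass
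\[
\frac1{\sqrt6}\left(\frac1k-\frac1l\right).
\]
\end{theorem}

\begin{remarks}
{\it 1.} There is no limit along the full sequence of integers. Every $\cA_n$ contains $1,2,\dots,48$ and $50$, but $49\notin\cA_n$ exactly when $n\equiv5\pmod7$. For these $n$, the single curve $\Gamma_{48,50}$ replaces $\Gamma_{48,49}$ and $\Gamma_{49,50}$.

{\it 2.} By Theorem \ref{T:zeros} (i), for large $n$ the polynomial $w^\mu F_n(w)$ is a product of linear and quadratic factors with positive coefficients. Up to a shift, the rank is therefore distributed as a sum of independent random variables with values in $\{0,1,2\}$.
\end{remarks}

In Section \ref{S:approx} we approximate $U(w;q)$ by a theta quotient times a smoothly truncated divergent series. Section \ref{S:phase} compares the resulting exponents and decides which amplitudes vanish. The asymptotic results are proved in Section \ref{S:asymp} and the results on zeros in Section \ref{S:zeros}. Section \ref{S:open} lists what remains open.

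\section{Approximation of the generating function}\label{S:approx}

Let $q=e^{2\pi i\tau}$ and $\sigma:=2\pi\Im\tau$, so that $|q|=e^{-\sigma}$. As usual $q^\alpha$ means $e^{2\pi i\alpha\tau}$. In this section $s\in\C$ is arbitrary and implied constants are absolute.

\subsection{A theta quotient}

For $\sigma\le1$, cut the circle $|q|=e^{-\sigma}$ into the Farey arcs of order $\lfloor\sigma^{-1/2}\rfloor$. On the arc around $h/k$ write
\[
\tau=\frac hk+\frac{it}{2\pi},\qquad t=\sigma(1+i\xi),
\]
so that $k^2|t|^2\ll\sigma$. Let $\tau'$ be the image of $\tau$ under a matrix in $\mathrm{SL}_2(\Z)$ with bottom row $(k,-h)$, and put $s':=s/(k\tau-h)$. Primes on $q,\sigma,x$ refer to the point $(s',\tau')$. Then
\begin{equation}\label{E:primed}
\sigma'=\frac{4\pi^2}{k^2\sigma(1+\xi^2)}\gg1,\qquad a':=\frac{x'}{\sigma'}=\frac{k(y-x\xi)}{2\pi}.
\end{equation}
We often use the following identity, valid for all $\phi\in\C$:
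\begin{equation}\label{E:square}
\Re\frac{\phi^2}t=\frac1\sigma\left((\Re\phi)^2-\frac{(\Im\phi-\xi\Re\phi)^2}{1+\xi^2}\right).
\end{equation}

Put $P=P(s;\tau):=(-wq)_\infty(-w^{-1}q)_\infty$. For $k\in\N$ and odd $j$ define
\[
\phi_{k,j}:=\sqrt{\left(s-\frac{\pi ij}k\right)^2+\frac{\pi^2}{3k^2}},
\]
so that $\phi_{k,1}=\phi_k$ and $\phi_{1,-1}=\phi_{-1}$.

\begin{lemma}\label{L:theta}
On the arc around $h/k$ we have
\[
\sh P=e^{\frac t{12}}\sum_{j\text{ odd}}\varepsilon_j\,e^{\phi_{k,j}^2/2t}+O\left(e^{x^2/2\sigma}\right),
\]
where $|\varepsilon_j|=1$ and $\varepsilon_{\pm1}=\pm ie^{-2\pi i\ds(h,k)}$. Moreover,
\begin{equation}\label{E:term}
\left|e^{\phi_{k,j}^2/2t}\right|=\exp\left(\frac{x^2}{2\sigma}+\frac{\sigma'}{24}-\frac{\sigma'}2\left(a'-\frac j2\right)^2\right)\le e^{(\Re\phi_{k,j})^2/2\sigma}.
\end{equation}
The sum of these moduli over any set of $j$ is at most a constant times its largest term.
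\end{lemma}

\begin{proof}
The transformation laws of the Jacobi theta function and of $\eta(\tau)=q^{1/24}(q)_\infty$, with the triple product identity, give
\[
\sh P=ie^{-2\pi i\ds(h,k)}\,\frac{e^{\frac{s^2}{2t}-\frac{\pi^2}{3k^2t}+\frac t{12}}}{(q';q')_\infty}\sum_{j\text{ odd}}(-1)^{\frac{j-1}2}e^{\frac{js'}2}(q')^{\frac{j^2-1}8}.
\]
Collecting exponents, we obtain the stated sum multiplied by $1/(q';q')_\infty=1+O(e^{-\sigma'})$. Both parts of \eqref{E:term} follow from \eqref{E:square}. Since $\sigma'\gg1$, they imply the last claim and the error term.
\end{proof}

\subsection{The Appell sums}

The mock modularity of $U$ was used in \cite{Rh} for $w=1$ and was developed in two variables in \cite{BF}. We need a bound for its completion that is uniform in $w$. For real $\nu\ne0$ and $a$ put
\[
c(\nu,a;\sigma):=\tfrac12\left(\sgn\nu-\erf\left(\sqrt\sigma(\nu-a)\right)\right).
\]
Let $c_0$ be $\sgn\nu$ if $\nu$ lies strictly between $0$ and $a$, and $0$ otherwise. Then $|c|\le1$ and $|c-c_0|\le e^{-\sigma(\nu-a)^2}$. Hence
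\begin{equation}\label{E:c}
|c-c_0|\,e^{\sigma(\frac{\nu^2}2-a\nu)}\le e^{-\frac\sigma2((\nu-a)^2+a^2)},\qquad |c|\,e^{\sigma(\frac{\nu^2}2-a\nu)}\le e^{-\frac{\sigma\nu^2}4}.
\end{equation}
Define
\begin{align*}
T&:=\sum_{b\in\Z}c\left(b+\tfrac12,\tfrac{2x}\sigma;\sigma\right)(-1)^bw^{-2b-1}q^{-\frac{b(b+1)}2},\\
S&:=\sum_{\gcd(j,6)=1}\left(\frac{12}j\right)c\left(\tfrac j6,\tfrac x\sigma;3\sigma\right)e^{-\frac{js}2}q^{\frac{1-j^2}{24}},\\
\widehat U(s;\tau)&:=q^{-\frac1{24}}\left(\sh(U-PT)-S\right).
\end{align*}
By \eqref{E:c}, both $T$ and $S$ are $O(\sigma^{-1/2})$ for $\sigma\le1$. The function $\widehat U$ is odd in $s$.

We recall a theorem of Zwegers \cite{Zw1,Zw2}. With $\nu$ running over $\Z+\frac12$ and $\ell$ odd, let
\begin{gather*}
\vartheta(z;\tau):=\sum_\nu q^{\frac{\nu^2}2}e^{2\pi i\nu(z+\frac12)},\qquad
R(z;\tau):=2\sum_\nu c\left(\nu,-\tfrac{\Im z}{\Im\tau};\sigma\right)(-1)^{\nu-\frac12}q^{-\frac{\nu^2}2}e^{-2\pi i\nu z},\\
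\begin{aligned}
\widehat A_\ell(z_1,z_2;\tau):={}&e^{\pi i\ell z_1}\sum_{r\in\Z}\frac{(-1)^rq^{\frac{\ell r(r+1)}2}e^{2\pi irz_2}}{1-e^{2\pi iz_1}q^r}\\
&+\frac i2\sum_{r=0}^{\ell-1}e^{2\pi irz_1}\vartheta(z_2+r\tau;\ell\tau)R(\ell z_1-z_2-r\tau;\ell\tau).
\end{aligned}
\end{gather*}
For $n_1,n_2\in\Z$ and $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\Z)$ one has
\begin{align*}
\widehat A_\ell(z_1+n_1\tau,z_2+n_2\tau;\tau)&=(-1)^{n_1}e^{2\pi i((\ell n_1-n_2)z_1-n_1z_2)}q^{\frac{\ell n_1^2}2-n_1n_2}\widehat A_\ell(z_1,z_2;\tau),\\
\widehat A_\ell\left(\tfrac{z_1}{c\tau+d},\tfrac{z_2}{c\tau+d};\tfrac{a\tau+b}{c\tau+d}\right)&=(c\tau+d)\,e^{\frac{\pi ic(2z_1z_2-\ell z_1^2)}{c\tau+d}}\widehat A_\ell(z_1,z_2;\tau).
\end{align*}

By \cite[equation (2.1)]{BJMR},
\[
\left(1+w^{-1}\right)(q)_\infty U=\sum_{r\in\Z}\frac{w^{-r}q^{\frac{r(r+1)}2}-(-1)^rq^{\frac{r(3r+1)}2}}{1+wq^r}.
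\]
Put $\zeta:=\frac s{2\pi i}$ and $\Theta:=-i\vartheta(\zeta;\tau)/\eta(\tau)=\sh q^{1/12}P$. The definitions give
\[
T=-\tfrac12q^{\frac18}R(2\zeta;\tau),\qquad S=\tfrac12q^{-\frac18}\left(e^sR(3\zeta-\tau;3\tau)-e^{-s}R(3\zeta+\tau;3\tau)\right).
\]
Since $\vartheta(\pm\tau;3\tau)=\mp iq^{-1/8}(q)_\infty$ and $\vartheta(0;3\tau)=0$, we find
\begin{equation}\label{E:Uhat}
\eta\,\widehat U=\widehat A_1(\zeta,-\zeta;\tau)-e^{-s}\widehat A_3(\zeta,-\tau;\tau)=\widehat A_1(\zeta,-\zeta;\tau)-\widehat A_3(\zeta,0;\tau).
\end{equation}
So $\widehat U$ transforms like a Jacobi form of weight $\frac12$ and index $-\frac32$. In particular,
\begin{equation}\label{E:norm}
\sigma^{\frac14}e^{\frac{3x^2}{2\sigma}}\left|\widehat U(s;\tau)\right|
\end{equation}
is unchanged by $s\mapsto s+2\pi i\tau$ and by $(s,\tau)\mapsto(s',\tau')$.

Now put
\[
g(a):=\tfrac1{24}-\tfrac12\left(a-\tfrac12\right)^2-\tfrac12\left(2a-\tfrac12\right)^2=\tfrac1{60}-\tfrac52\left(a-\tfrac3{10}\right)^2=\tfrac{a^2}5-\tfrac{27}{10}\left(a-\tfrac5{18}\right)^2.
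\]
Let $\omega$ be the even, $1$-periodic function that equals $0$ on $[0,\frac16]$, equals $\frac32(a-\frac16)^2$ on $[\frac16,\frac14]$, and equals $\max(g(a),0)$ on $[\frac14,\frac12]$. It is continuous. On $[0,\frac12]$ we have $g\le\omega$, because $g<0$ on $[0,\frac16]$ and $\frac32(a-\frac16)^2=g(a)+(2a-\frac12)^2$. Furthermore,
\begin{equation}\label{E:omega}
\omega(a)\le\min\left(\tfrac{a^2}5,\tfrac1{60}\right)\quad(a\in\R),\qquad
\omega(a)\le\min\left(\tfrac{a^2}6,\tfrac1{96}\right)\quad\left(|a|\le\tfrac14\right).
\end{equation}

\begin{proposition}\label{P:approx}
On the arc around $h/k$ we have
\[
\sh(U-PT)\ll\sigma^{-\frac12}\left(1+e^{\Psi_{k,\xi}(s)/2\sigma}\right),
\]
where
\[
\Psi_{k,\xi}(s):=\frac{8\pi^2}{k^2(1+\xi^2)}\,\omega\left(\frac{k(y-x\xi)}{2\pi}\right)-3x^2.
\]
\end{proposition}

\begin{proof}
By \eqref{E:primed} and the invariance of \eqref{E:norm}, it suffices to prove
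\begin{equation}\label{E:cusp}
e^{\frac32\sigma a^2}\widehat U\ll e^{\sigma\omega(a)}\qquad\text{for }\sigma\gg1,\quad a:=\frac x\sigma.
\end{equation}
By periodicity and oddness we may assume $0\le a\le\frac12$. Then
\[
U\ll e^{-\sigma},\qquad \sh P=e^{\frac s2}\left(1+O\left(e^{-a\sigma}\right)\right).
\]
The first inequality in \eqref{E:c} gives
\[
S=\mathbf 1_{a>\frac16}\,e^{-\frac s2}+O\left(e^{-\sigma(\frac1{24}+\frac32a^2)}\right),\qquad
T=\mathbf 1_{a>\frac14}\,w^{-1}+O\left(e^{-\sigma(\frac18+2a^2+\frac12(2a-\frac12)^2)}\right).
\]
Note that $e^{-s/2}=-\sh Pw^{-1}+O(e^{-3a\sigma/2})$. Also $\frac1{24}+\frac32a^2$ is at most $1-\frac a2$, and it is at most $\frac32a$ if $a>\frac16$. Therefore
\begin{equation}\label{E:cuspmain}
\widehat U=-q^{-\frac18}\,\Theta\cdot\left(T-\mathbf 1_{a>\frac16}\,w^{-1}\right)+O\left(e^{-\frac32\sigma a^2}\right).
\end{equation}
Inserting the estimate for $T$ yields
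\[
e^{\frac32\sigma a^2}\widehat U\ll1+e^{\sigma g(a)}+\mathbf 1_{\frac16<a\le\frac14}\,e^{\frac32\sigma(a-\frac16)^2},
\]
which implies \eqref{E:cusp}.
\end{proof}

\section{Dominant exponents and Kloosterman sums}\label{S:phase}

\subsection{Comparison of the exponents}

\begin{lemma}\label{L:phase}
Let $\cA\subset\N$ contain all numbers $2^a3^b$, put $\Phi:=\sup_{k\in\cA}\Re\phi_k$, and let $s\in\cS\setminus\{0\}$.
\begin{enumerate}
\item[(a)] We have $(\Re\phi_{k,j})^2\le x^2+\frac{\pi^2}{3k^2}$, with equality only if $ky=j\pi$.
\item[(b)] We have $\Phi^2\ge x^2+\frac{y^2}3$, with strict inequality unless $y\in\{\frac\pi2,\pi\}$. If $y\le\frac\pi3$, then $\Phi^2>\frac25y^2$. In particular $\Phi>|x|$, so by {\rm(a)} the supremum is locally a maximum over a finite set.
\item[(c)] If $k\in\N$ and $j\ne1$ is odd, then $\Re\phi_{k,j}<\Phi$, except that $\Re\phi_{-1}=\Phi$ when $y=0$.
\item[(d)] At most two elements of $\cA$ attain the maximum. Two elements $k<l$ attain it exactly when they are consecutive in $\cA$ and $s\in\gamma_{k,l}$. Outside $\gamma_{1,2}$ only $k=1$ attains it.
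\item[(e)] If $s\ne\frac{\pi i}2$, then $\Psi_{k,\xi}(s)<\Phi^2$ for all $k\in\N$ and $\xi\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $G>0$, the numbers $\Re\sqrt Z-G$ and $\Re Z-G^2+(\Im Z)^2/4G^2$ have the same sign. Hence for $G>|x|$,
\begin{equation}\label{E:sign}
\sgn(\Re\phi_{k,j}-G)=\sgn\left(\rho-Q(k,j)\right),
\end{equation}
where
\[
\rho:=\frac{\pi^2G^2}{3(G^2-x^2)}\ge\frac{\pi^2}3,\qquad Q(k,j):=k^2G^2+(ky-j\pi)^2.
\]

(a) Take $G^2=x^2+\frac{\pi^2}{3k^2}$ in \eqref{E:sign}, so that $\rho=k^2G^2$.

(b) If $y=0$, let $G$ decrease to $|x|$ in \eqref{E:sign}. This gives $\Re\phi_1>|x|$. For $y>0$ use
\begin{equation}\label{E:lower}
(\Re\phi_k)^2\ge\Re\left(\phi_k^2\right)=x^2+\frac{y^2}2-\frac23\left(\frac\pi k-\frac{3y}2\right)^2.
\end{equation}
The list $1,2,3,4,6,8,12,\dots$ contains a $k$ with $y\le\frac\pi k\le2y$. Both inequalities can be made strict unless $y\in\{\frac\pi2,\pi\}$. If $y\le\frac\pi3$, the list contains a $k$ with $\frac65y\le\frac\pi k\le\frac95y$, and then $\Phi^2\ge\frac{11}{25}y^2$.

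(c) Take $G=\Phi$. Then $Q(k',1)\ge\rho$ for all $k'\in\cA$. Suppose that $Q(k,j)\le\rho$ with $j\ne1$. If $|ky-j\pi|\ge\pi$, then
\[
Q(k,j)\ge G^2+\pi^2\ge Q(1,1)\ge\rho,
\]
and equality forces $k=1$, $y=0$, $j=-1$. Otherwise $j\ge3$ and $ky>2\pi$. Choose a power of two $k'$ with $|k'y-\pi|\le\frac\pi3$. Then $k'<\frac23k$, so
\[
Q(k',1)\le\tfrac49k^2G^2+\tfrac{\pi^2}9\le\tfrac79\rho,
\]
a contradiction. For $y=0$ we have $\Re\phi_{-1}=\Re\phi_1$, and this equals $\Phi$ since $Q(k,1)$ increases with $k$.

(d) The polynomial $Q(\kappa,1)-\rho=(G^2+y^2)\kappa^2-2\pi y\kappa+\pi^2-\rho$ is quadratic in $\kappa$ and is negative exactly between its roots. By \eqref{E:sign}, at most two elements attain the maximum. Two elements $k<l$ attain it exactly when they are consecutive in $\cA$ and are the roots of this polynomial for some $G>|x|$. The second condition reads
\[
G^2+y^2=\frac{2\pi y}{k+l},\qquad 1-\frac{G^2}{3(G^2-x^2)}=\frac{2y}{3Y_{k,l}}.
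\]
These equations force $0<y\le Y_{k,l}$, and eliminating $G$ gives \eqref{E:oval}. Conversely, $l\le2k$ implies $Y_{k,l}<\frac{2\pi}{k+l}$, so every point of $\gamma_{k,l}\setminus\{0\}$ yields such a $G$.

The part of $\cS$ outside $\gamma_{1,2}$ is connected, and $k=1$ is never tied for the maximum there. It attains the maximum at $s=\pi i$, and hence throughout that part.

(e) We have $(y-x\xi)^2\le(1+\xi^2)(x^2+y^2)$. For $k\ge2$, the bound \eqref{E:omega} therefore gives $\Psi_{k,\xi}\le\min(\frac25y^2,\frac{\pi^2}{30})$. This is less than $\Phi^2$ by (b).

For $k=1$, let $a$ be the distance from $(y-x\xi)/2\pi$ to $\Z$. If $a\le\frac14$ or $\omega(a)=0$, then $\Psi_{1,\xi}\le\frac13\min(y,\frac\pi2)^2$. This is less than $\Phi^2$ by (b), as $s\ne\frac{\pi i}2$. Otherwise $a>\frac14$ and $\omega(a)=g(a)$. Choose an odd $j$ with $|y-x\xi-j\pi|=\pi(1-2a)$. By \eqref{E:square} and (c),
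\[
\Psi_{1,\xi}=\Re\frac{\phi_{1,j}^2}{1+i\xi}-4x^2-\frac{\pi^2(4a-1)^2}{1+\xi^2}<(\Re\phi_{1,j})^2\le\Phi^2.\qedhere
\]
\end{proof}

\subsection{Vanishing of the amplitudes}

Put $\alpha_b:=(-1)^bK_k(n+\frac{b(b+1)}2)$. Replacing $b$ by $b+k$ changes the argument of $K_k$ by $0$ modulo $k$ if $k$ is odd, and by $\frac k2$ if $k$ is even. In both cases
\begin{equation}\label{E:anti}
\alpha_{b+k}=-\alpha_b.
\end{equation}

\begin{proposition}\label{P:kloosterman}
The numbers $\alpha_b$ all vanish if and only if $k\notin\cA_n$.
\end{proposition}

\begin{proof}
We use the classical congruences for the integer $D(h):=12k\,\ds(h,k)$ \cite[Chapter 3]{Ap}. Let $p^e\,\|\,12k$ with $e\ge1$. If $p\nmid k$, then $D(h)$ modulo $p^e$ does not depend on $h$. If $p\mid k$ and $\bar h$ is the inverse of $h$ modulo $p^e$, then modulo $p^e$ we have
\[
D(h)\equiv h+\bar h\quad(p\text{ odd}),\qquad D(h)\equiv h+(k^2+k+1)\bar h\quad(p=2).
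\]
By the Chinese Remainder Theorem, $K_k(N)$ is a nonzero constant times $\prod_{p\mid k}K^{(p)}(N)$, where $K^{(p)}(N)$ depends only on $N$ modulo $p^e$. For odd $p$,
\[
K^{(p)}(N)=\sum_{\substack{h\bmod p^e\\p\nmid h}}e^{2\pi ir_p((12N+1)h+\bar h)/p^e}
\]
with some integer $r_p$ prime to $p$. We may choose $b$ independently modulo powers of distinct primes. So it suffices to decide, for each $p\mid k$, whether $K^{(p)}(N)\ne0$ for some $N=n+\frac{b(b+1)}2$.

For $p=2$ this always holds. Indeed, $K_k$ is the discrete Fourier transform of a nonzero function, so $K^{(2)}$ is not identically zero. The triangular numbers cover all classes modulo $2^e$.

If $p$ is odd and $e=1$, then $K^{(p)}(N)\equiv-1$ modulo $1-e^{2\pi i/p}$, so it never vanishes. If $p$ is odd and $e\ge2$, we use Sali\'e's evaluation \cite[Section 12.3]{IK}. The sum vanishes unless $12N+1$ is a nonzero square modulo $p$. In that case it is a nonzero multiple of $\cos(4\pi v/p^e)$ or $\sin(4\pi v/p^e)$ with $p\nmid v$, and so it is nonzero. For $p=3$ the condition always holds.

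It remains to treat $p\ge5$ with $p^2\mid k$. Since $2(12N+1)=24n-1+3(2b+1)^2$, we ask for a solution of
\[
2X^2-3Z^2\equiv24n-1\pmod p,\qquad X\not\equiv0\pmod p.
\]
If $p\nmid24n-1$, the conic has at least $p-1\ge4$ points, and at most two of them have $X\equiv0$. If $p\mid24n-1$, a solution exists exactly when $(\frac6p)=1$.
\end{proof}

\section{Proof of Theorem \ref{T:principal}, Corollary \ref{C:prob}, and Theorem \ref{T:general}}\label{S:asymp}

Summing over the arcs with denominator $k$ will turn $T$ into
\[
T_k(t):=\sum_{b\in\Z}c\left(b+\tfrac12,\tfrac{2x}\sigma;\sigma\right)\alpha_b\,w^{-2b-1}e^{\frac{b(b+1)}2t}.
\]
For fixed $k$ we have $T_k\ll\sigma^{-1/2}$ by \eqref{E:c}. Away from the poles of $B_{k,n}$ we can be more precise.

\begin{lemma}\label{L:amplitude}
Suppose that $k$, $s$, and $\xi$ are bounded, and that $1+w^{-2k}$ is bounded away from zero. Then $T_k(t)=B_{k,n}(w)+O(\sqrt\sigma)$ as $\sigma\to0$.
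\end{lemma}

\begin{proof}
Put $f(\nu):=c(\nu,\frac{2x}\sigma;\sigma)e^{t(\nu^2-1/4)/2}$ and $\nu=b+\frac12$. By \eqref{E:anti},
\[
\left(1+w^{-2k}\right)^2T_k=\sum_{b\in\Z}\alpha_bw^{-2b-1}\big(f(\nu)-2f(\nu-k)+f(\nu-2k)\big).
\]
For bounded $\nu$ we have $f(\nu)=\frac12\sgn\nu+\frac12\erf(2x/\sqrt\sigma)+O(\sqrt\sigma)$. So, up to $O(\sqrt\sigma)$, the second difference is $1$ for $0\le b<k$ and $-1$ for $k\le b<2k$. These terms contribute $(1+w^{-2k})^2B_{k,n}(w)+O(\sqrt\sigma)$.

For all other $b$, the function $f$ is smooth on $[\nu-2k,\nu]$. We have $\frac{\partial c}{\partial\nu}=-\sqrt{\sigma/\pi}\,e^{-\sigma(\nu-2x/\sigma)^2}$. Estimating as in \eqref{E:c} gives
\[
e^{-2x\nu}f''(\nu)\ll\sigma e^{-\sigma\nu^2/8}.
\]
These terms therefore contribute $O(\sqrt\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
Let $k$ be dominant at $s_0=x_0+iy_0$. By Proposition \ref{P:kloosterman}, $B_{k,n}$ is not identically zero. A pole at $-e^{s_0}$ would require $x_0=0$ and $ky_0\in\frac\pi2+\pi\Z$. If $x_0=0$, then $\phi_k(s_0)$ is real, so equality holds in \eqref{E:lower}. Lemma \ref{L:phase} (b) then gives $\frac\pi2\le ky_0\le\pi$, and $ky_0=\frac\pi2$ only if $s_0=\frac{\pi i}2$. So there is no pole.

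Write $\Phi=\Phi_n$. By Lemma \ref{L:phase} (b), applied to the set of numbers $2^a3^b$, we can fix $J\ge2$ such that, for all $n$ and $k$,
\[
x_0^2+\frac{\pi^2}{3J^2}<\Phi(s_0)^2,\qquad|\phi_k(s_0)|^2<J\,\Phi(s_0)^2.
\]
Near $s_0$, the function $\Phi$ depends only on $\cA_n\cap[1,J]$. There are finitely many possibilities for this set, so we may regard it as fixed.

We apply Cauchy's formula on the circle with $\sigma:=\Phi(s)/M$. Then $n\sigma=\Phi^2/2\sigma=M\Phi/2$. Call a function on the circle \emph{negligible} if it is $O(M^{O(1)}e^{(\Phi^2-\delta)/2\sigma})$ for some fixed $\delta>0$. Its contribution to the coefficient of $q^n$ is exponentially smaller than $e^{M\Phi}$. For $s$ near $s_0$, the following are negligible.
\begin{itemize}
\item The error in Proposition \ref{P:approx}. This follows from Lemma \ref{L:phase} (e) and continuity. Only a compact set of pairs $(k,\xi)$ matters, because $\omega$ is bounded.
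\item The function $\sh PT$ wherever $k>J$ or $|\xi|>J$. This follows from Lemma \ref{L:theta}, since $\sigma'/24\le\pi^2/6J^2\sigma$ there.
\item Elsewhere, $T$ times the error term in Lemma \ref{L:theta}, and $T$ times the terms with $j\ne1$ and $(k,j)\ne(1,-1)$. Here $a'$ is bounded, so the largest such term has bounded $j$, and Lemma \ref{L:phase} (c) applies.
\end{itemize}
Let $L$ be the segment from $\sigma(1-iJ)$ to $\sigma(1+iJ)$, and put $T_{-1}:=-T_1$. Summing over $h$, we obtain for some $\delta>0$
\begin{equation}\label{E:major}
\sh F_n(w)=i\sum_{\substack{-1\le k\le J\\k\ne0}}\frac1{2\pi i}\int_Le^{\frac{\phi_k^2}{2t}+(n+\frac1{12})t}\,T_k(t)\,dt+O\left(e^{M(\Phi-\delta)}\right).
\end{equation}

For positive $k\notin\cA_n$ we have $T_k=0$ by Proposition \ref{P:kloosterman}. The other indices that are not dominant at $s_0$ give negligible terms by \eqref{E:term}. For dominant $k$, Lemma \ref{L:amplitude} gives $e^{t/12}T_k=B_{k,n}(w)+O(M^{-1/2})$ on $L$. By \eqref{E:square}, whenever $\Re\phi>0$,
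\begin{equation}\label{E:abs}
\int_L\left|e^{\frac{\phi^2}{2t}+nt}\right||dt|\ll\frac{\sigma^{\frac32}}{\Re\phi}\,e^{\frac{(\Re\phi)^2}{2\sigma}+n\sigma}.
\end{equation}
Thus replacing $e^{t/12}T_k$ by $B_{k,n}(w)$ costs $O(M^{-2}e^{M\Phi})$.

Finally, close $L$ by the arc $|t|=\sigma\sqrt{1+J^2}$, $\Re t\le\sigma$. On this arc $|e^{\phi_k^2/2t}|\le e^{|\phi_k|^2/2J\sigma}$, which is negligible by the choice of $J$. The residue at $t=0$ is a Bessel function:
\begin{equation}\label{E:bessel}
\frac1{2\pi i}\oint e^{\frac{\phi_k^2}{2t}+nt}dt=\frac{\phi_k}MI_1(M\phi_k)=\frac{\sqrt{\phi_k}\,e^{M\phi_k}}{\sqrt{2\pi}\,M^{\frac32}}\left(1+O\left(M^{-1}\right)\right).
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:principal}]
By conjugation we may assume $\Im z\le0$. Put $s=z+\pi i$. By Lemma \ref{L:phase} (c) and (d), only $k=1$ is dominant. We have $\phi_1=\sqrt{z^2+\pi^2/3}$, $B_{1,n}(w)=1/(2\cosh z)$, and $\sinh(\frac s2)=i\cosh(\frac z2)$. So Theorem \ref{T:general} gives the formula. The claim about the boundary follows from Theorem \ref{T:measure}, since $1$ and $2$ lie in every $\cA_n$. The proof of that theorem does not use this claim.
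\end{proof}

\begin{proof}[Proof of Corollary \ref{C:prob}]
For (i), take logarithms in Theorem \ref{T:principal} on $|z|\le1$ and apply Cauchy's estimates.

For (ii), note that $\beta$ is bounded and write
\[
u(m,n)=\frac1{2\pi}\int_{-\pi}^\pi F_n\left(e^{\beta+i\theta}\right)e^{-m(\beta+i\theta)}d\theta.
\]
Theorem \ref{T:general} gives $M^{-1}\log|F_n|\le\sup_{k\in\N}\Re\phi_k+o(1)$ locally uniformly. By the maximum principle this also holds near $w=-1,\pm i$. Put $\phi(z):=\sqrt{z^2+\pi^2/3}$. By Lemma \ref{L:phase} (a), outside any fixed neighborhood of $\theta=0$ the integrand is exponentially smaller than $e^{M\phi(\beta)-m\beta}$. Near $\theta=0$ we insert Theorem \ref{T:principal} and apply Laplace's method, using
\[
M\phi'(\beta)=m,\qquad\phi''(\beta)=\frac{\pi^2}{3\phi(\beta)^3},\qquad\phi(\beta)=\frac{\pi M}{\sqrt{3(M^2-m^2)}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T:zeros} and Theorem \ref{T:measure}}\label{S:zeros}

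Theorem \ref{T:general} does not cover the points $\pm i$ or unbounded $w$. We treat these first.

\subsection{Two further asymptotic ranges}

\begin{proposition}\label{P:neari}
There is a $\delta>0$ such that, for all large $n$, we have $F_n(-e^s)\ne0$ whenever $|s-\frac{\pi i}2|\le\delta$ and $y\ge\frac\pi2$.
\end{proposition}

\begin{proof}
We follow the proof of Theorem \ref{T:general} with $s_0=\frac{\pi i}2$. The indices dominant at $s_0$ are $1$ and $2$, and $\Phi(s_0)^2=\frac{\pi^2}{12}$. For $y\ge\frac\pi2$ we have $\Phi=\Re\phi_1$. If $k\ge2$ or $|\xi|\ge2$, then $\Psi_{k,\xi}\le\frac{\pi^2}{30}$. So the error in Proposition \ref{P:approx} is negligible except on the segment $L$ of the arc with $k=1$.

On that segment $a'$ is close to $\frac14$. Apply \eqref{E:cuspmain} at $(s',\tau')=(s/\tau,-1/\tau)$ and transform back, using \eqref{E:Uhat} and $\Theta(s';\tau')=-ie^{\pi i\zeta^2/\tau}\Theta(s;\tau)$. This gives
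\[
\widehat U=-\frac{\Theta}{\sqrt{-i\tau}}\left(\tfrac12e^{\frac{4\pi i\zeta^2}\tau}R\left(\tfrac{2\zeta}\tau;-\tfrac1\tau\right)-e^{\frac{\pi i(2\zeta-1/2)^2}\tau}\right)+O\left(\sigma^{-\frac12}\right).
\]
The Mordell integral $\mathfrak h(z):=\int_\R e^{\pi i\tau v^2-2\pi zv}\,dv/\cosh(\pi v)$ satisfies \cite[Propositions 1.2 and 1.10]{Zw1}
\[
\mathfrak h(z)=R(z;\tau)+\frac{e^{\pi iz^2/\tau}}{\sqrt{-i\tau}}R\left(\tfrac z\tau;-\tfrac1\tau\right),\qquad
\mathfrak h(z)+\mathfrak h(z-1)=\frac{2e^{\pi i(z-1/2)^2/\tau}}{\sqrt{-i\tau}}.
\]
By the definition of $\widehat U$, it follows that $U=e^{-t/8}PH+O(\sigma^{-1/2})$ with $H:=\frac12\mathfrak h(2\zeta-1)$. Put $\epsilon:=-2is-\pi$, so that $\Re\epsilon\ge0$ and $|\epsilon|\le2\delta$. Then
\[
H=\int_\R\frac{e^{-\frac{tv^2}2-\epsilon v}}{1+e^{-2\pi v}}dv=\frac1{\sqrt t}f\left(\frac\epsilon{\sqrt t}\right)+O(1),\qquad f(z):=\int_0^\infty e^{-\frac{v^2}2-zv}dv.
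\]

The asymptotics of the error function give $f(z)\sim1/z$ in closed subsectors of $|\arg z|<\frac{3\pi}4$. Hence $t^{-1/2}f(\epsilon/\sqrt t)\ll\sigma^{-1/2}$ within distance $\frac\sigma2$ of $L$. By Cauchy's estimate, its $t$-derivative on $L$ is $O(\sigma^{-3/2})$. The point $t_1:=\phi_1/M$ lies on $L$, and by \eqref{E:square} the function $|e^{\phi_1^2/2t}|$ has Gaussian decay on the scale $\sigma^{3/2}$ around $t_1$. Thus replacing $t$ by $t_1$ in $H$ costs $O(M^{-3/2}e^{M\Phi})$. The term $k=2$ of \eqref{E:major} obeys the same bound, by Lemma \ref{L:amplitude} and \eqref{E:abs}. Therefore
\begin{equation}\label{E:neari}
\sh F_n(w)=\frac{i\sqrt{\phi_1}\,e^{M\phi_1}}{\sqrt{2\pi}\,M^{\frac32}}\left(\frac1{\sqrt{t_1}}f\left(\frac\epsilon{\sqrt{t_1}}\right)+O(1)\right).
\end{equation}

For real $v$ we have $\Re f(iv)=\sqrt{\pi/2}\,e^{-v^2/2}>0$. By the minimum principle, $\Re f>0$ on $\Re z\ge0$. Together with $f(z)\sim1/z$, this gives $|f(z)|\gg(1+|z|)^{-1}$ in a slightly wider sector. Since $\arg t_1=O(\delta)$, the first term in the parentheses in \eqref{E:neari} has modulus $\gg(\delta+\sqrt\sigma)^{-1}$. It exceeds the error term when $\delta$ is small and $n$ is large.
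\end{proof}

\begin{proposition}\label{P:large}
Put $Z_k:=\sqrt{\phi_k}\,e^{M\phi_k}$. If $x\to\infty$ and $x^3=o(M)$, then uniformly for $|y|\le\pi$,
\[
\sh w\,F_n(w)=\frac i{\sqrt{2\pi}\,M^{\frac32}}\Big(Z_1-Z_{-1}+o\big(|Z_1|+|Z_{-1}|\big)\Big).
\]
\end{proposition}

\begin{proof}
By conjugation we may assume $y\ge0$. Put $G_j:=\Re\phi_{1,j}$. By \eqref{E:sign},
\[
G_j^2=x^2+\frac{\pi^2}3-\frac{\pi^2}3\cdot\frac{(y-j\pi)^2}{G_j^2+(y-j\pi)^2}.
\]
Hence $\Phi^2=G_1^2=x^2+\frac{\pi^2}3+o(1)$, and $G_1^2-G_j^2\gg j^2/x^2$ for $3\le|j|\le x$.

We repeat the proof of Theorem \ref{T:general} with $\sigma=G_1/M$ and $J=2$. The estimates of Section \ref{S:approx} are uniform in $s$. Since $1/\sigma\ge M^{2/3}$, negligible terms remain negligible after multiplication by $e^{O(x)}$.

On the whole circle we have $T=w^{-1}(1+o(1))$. Indeed, with $\nu=b+\frac12$, the terms with $\frac32\le\nu<2x/\sigma$ have modulus at most $e^{-x\nu}$. The terms with $\nu<0$ or $\nu\ge2x/\sigma$ total $O(\sigma^{-1/2}e^{-2x^2/\sigma})$ by \eqref{E:c}.

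The error in Proposition \ref{P:approx} is negligible because $\Psi_{k,\xi}<0$. If $k\ge2$ or $|\xi|\ge2$, then $\sh P\ll e^{(x^2+\pi^2/12)/2\sigma}$, which is negligible. On $L$ with $k=1$, the terms with $|j|>x$ total $O(e^{x^2/2\sigma})$ by \eqref{E:term}. By \eqref{E:abs}, the terms with $3\le|j|\le x$ contribute
\[
\ll M^{-\frac32}|Z_1|\sum_{j\ge3}e^{-c_1j^2M/x^3}=o\left(M^{-\frac32}|Z_1|\right)
\]
for some $c_1>0$. The terms $j=\pm1$ are evaluated by \eqref{E:abs} and \eqref{E:bessel} as before.
\end{proof}

\subsection{Location of the zeros}

\begin{proof}[Proof of Theorem \ref{T:zeros} {\rm(ii)}]
Suppose that, for infinitely many $n$, there is a zero $w_n=-e^{s_n}$ outside the given neighborhood that is non-real or multiple. Then $w_n$ and $\overline{w_n}$ account for two zeros, counted with multiplicity. By symmetry we may take $s_n=x_n+iy_n\in\cS$ with $x_n\ge0$. After passing to a subsequence, one of the following two cases holds.

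\smallskip
\emph{Case 1: either $s_n$ converges, or $x_n\to\infty$ with $x_n^3=o(M)$.}
If $s_n\to s_0$, then $s_0$ is real and positive by the formula in Theorem \ref{T:principal}. Put
\[
\psi:=M(\phi_{-1}-\phi_1)+\tfrac12\log(\phi_{-1}/\phi_1),
\]
which is purely imaginary on the positive real axis. By Theorem \ref{T:general} and conjugation, or by Proposition \ref{P:large}, the function $F_n(-e^s)$ is a zero-free holomorphic multiple of
\[
f_n(s)=1-e^{\psi(s)}+o\left(1+\left|e^{\psi(s)}\right|\right).
\]

Write $\psi'(x_n)=i\lambda_n$, where $\lambda_n$ is real. We claim that $|\lambda_n|\to\infty$, and that $\psi'=i\lambda_n(1+o(1))$ within distance $o(1)$ of the segment $[x_n,s_n]$. If $x_n\to\infty$, this follows from $\phi_{-1}'-\phi_1'=\frac{2\pi^3i}{3x^3}+O(x^{-4})$. If $s_n\to s_0$, it follows because $\phi_1'(s_0)$ is not real. Indeed, $\phi_1'(s_0)^{-2}=1+\frac{\pi^2}3(s_0-\pi i)^{-2}\notin\R$.

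Since $f_n(s_n)=0$, we have $e^{\psi(s_n)}\to1$. As $\Re\psi(s_n)=-\lambda_ny_n(1+o(1))$, we get $\lambda_ny_n\to0$. Hence $f_n(x_n+v/\lambda_n)\to1-e^{iv}$ locally uniformly in $v$. The limit has a simple zero at $v=0$, while the two zeros $v=\pm i\lambda_ny_n$ tend to $0$. This contradicts Hurwitz's theorem.

\smallskip
\emph{Case 2: $x_n\gg M^{1/3}$.}
Here we work with the coefficients. Let $p$ be the partition function, with $p(N)=0$ for $N<0$. Put $N_m:=n-\binom{m+2}2$ and $d:=M-m$. Expanding \cite[Theorem 1.1]{BJMR} gives, for $m\ge0$,
\begin{align*}
u(m,n)&=\sum_{a,b\ge0}(-1)^{a+b}\,p\left(n-\tfrac12(m+a+b+1)(m+a+3b+2)\right)\\
&=p(N_m)+O\big(n\,p(N_m-m-2)\big).
\end{align*}
Since $N_m\le Md$, this and symmetry give $\log u(m,n)\ll\sqrt{Md}$ for all $|m|\le\mu$. Now compare with the top term $u(\mu,n)w^\mu$. For $|w|\asymp|w_n|$, the terms of $F_n(w)$ with $d>\sqrt M$ total $o(|w|^\mu)$, and we may discard them. The same comparison shows that the largest term of $F_n(|w_n|)$ has an index $m_0$ with $M-m_0\ll M^{1/3}$.

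Recall the Hardy--Ramanujan formula $\log p(N)=\pi\sqrt{2N/3}-\log(4\sqrt3N)+O(N^{-1/2})$. For $d\le2\sqrt M$ it gives $u(m,n)=p(N_m)(1+O(e^{-c_2M^{1/4}}))$ with some $c_2>0$. Taking second differences, we find for $m<\mu$ and $d\le\sqrt M$ that
\[
v_m:=\log\frac{u(m,n)^2}{u(m-1,n)u(m+1,n)}\asymp\frac{\sqrt M}{d^{3/2}},\qquad\text{and}\qquad v_m\sim\frac{\pi\sqrt M}{2\sqrt6\,d^{3/2}}\quad\text{if }d\to\infty.
\]
For bounded $d$ it is enough to use $\log p(N)=\pi\sqrt{2N/3}+O(\log(N+2))$. Set $v_\mu:=\infty$.

Put $e_j:=u(m_0+j,n)|w_n|^j/u(m_0,n)$. In the retained range this sequence is log-concave, and $e_j\le e_0=1$. Also $v_{m_0+j}\gg1$ for $|j|\le M^{1/3}$. Hence
\[
e_j\le e^{-c_3(|j|-1)\min(|j|,M^{1/3})}
\]
for some $c_3>0$. Along a subsequence, $\sum_je_jX^j$ therefore converges locally uniformly on $\C^*$, and $v_{m_0}\to v\in(0,\infty]$. If $v<\infty$, the limit is $\sum_{j\in\Z}e^{\theta j-vj^2/2}X^j$ with $\theta$ real. If $v=\infty$, the limit is $1+\theta X^{\pm1}$ with $0\le\theta\le1$. In both cases all zeros of the limit are real and simple, in the first case by the triple product identity. The two zeros $w_n/|w_n|$ and $\overline{w_n}/|w_n|$ again contradict Hurwitz's theorem.
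\end{proof}

\begin{proof}[Proof of Theorem \ref{T:zeros} {\rm(i)}]
Since $F_n$ has no positive zeros, part (ii) shows that zeros with $\Re w\ge0$ can accumulate only on $\cE$, and so only at $\pm i$. Proposition \ref{P:neari} and conjugation exclude this. The points $\pm i$ lie on $\Gamma_{1,2}$ and its conjugate, so they are limits of zeros by Theorem \ref{T:measure}.
\end{proof}

\subsection{Distribution of the zeros}

The passage from competing exponentials to a distribution of zeros is a standard use of potential theory; compare \cite{BG,So}.

\begin{proof}[Proof of Theorem \ref{T:measure}]
Let $\Phi$ be as in Lemma \ref{L:phase}. We regard it as a function of $w\in\C^*$ that is symmetric under conjugation. The functions $M^{-1}\log|F_n|$ are subharmonic on $\C^*$ and locally uniformly bounded above. For each $k$ there are only finitely many functions $B_{k,n}$. So Theorem \ref{T:general} and Lemma \ref{L:phase} (d) show that $M^{-1}\log|F_n|\to\Phi$ almost everywhere. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}, the convergence holds in $L^1_{\rm loc}$. Taking Laplacians, we see that the normalized counting measures converge vaguely to $\mathfrak m:=\frac1{4\pi}\Delta\Phi$.

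There is no atom at $w=-1$, because $\Phi$ is bounded near that point. By Lemma \ref{L:phase} and Theorem \ref{T:principal}, the function $\Phi$ is harmonic off the stated curves and the negative axis. Near a point of $\gamma_{k,l}\setminus\{0\}$ we have $\Phi=\max(\Re\phi_k,\Re\phi_l)$. Hence $\Delta\Phi=|d(\phi_k-\phi_l)|$ along the curve. The same holds on $\R\setminus\{0\}$ with the indices $1$ and $-1$. In each case the set where the two real parts agree is locally a single arc. So the difference of the two functions has no critical point on it, and its imaginary part is strictly monotone along it. This identifies the support, and it shows that each mass is determined by limits at the endpoints.

As $s\to0$ with $\pm x>0$, we have $\phi_k\to\mp\frac{\pi i}k\sqrt{2/3}$. Thus
\[
\mathfrak m(\Gamma_{k,l})=\frac1{4\pi}\cdot2\pi\sqrt{\frac23}\left(\frac1k-\frac1l\right)=\frac1{\sqrt6}\left(\frac1k-\frac1l\right).
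\]
These masses telescope, so the curves and their conjugates have total mass $\sqrt{2/3}$. As $s$ runs from $0$ to $+\infty$, the function $\Im(\phi_{-1}-\phi_1)$ runs from $2\pi\sqrt{2/3}$ to $2\pi$. By symmetry, the negative $w$-axis has mass $1-\sqrt{2/3}$. Hence $\mathfrak m$ is a probability measure, and the convergence is weak.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:zeros} {\rm(iii)}]
It suffices to argue along sequences for which $\cA_n$ converges. The negative axis is closed in $\C^*$. By Theorem \ref{T:measure}, the upper limit of the proportion is therefore at most $1-\sqrt{2/3}$. Let $I$ be a compact subset of $(-\infty,0)\setminus\{-1\}$. By part (ii), all zeros in a fixed small open neighborhood of $I$ are real for large $n$. So the lower limit is at least $\mathfrak m(I)$. Letting $I$ exhaust $(-\infty,0)\setminus\{-1\}$ completes the proof.
\end{proof}

\section{Remaining questions}\label{S:open}

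Our results leave three questions open. First, we have not computed how large $n$ must be in Theorem \ref{T:zeros} (i). Does that statement hold for every $n$? Second, at $w=-1$, where all the ovals meet, the maximum principle gives only $|F_n(-1)|\le e^{o(\sqrt n)}$. What is the true size of $F_n(-1)$? Third, a zero of $B_{k,n}$ in the region where $k$ alone is dominant attracts a bounded number of zeros of $F_n$. Such points do not affect Theorem \ref{T:measure}, and we have not determined for which $k$ and $n$ they occur.

\begin{thebibliography}{99}

\bibitem{Ap} T. Apostol, \emph{Modular functions and Dirichlet series in number theory}, 2nd ed., Grad. Texts in Math. {\bf 41}, Springer, 1990.

\bibitem{BG} R. Boyer and W. Goh, \emph{Partition polynomials: asymptotics and zeros}, Tapas in experimental mathematics, Contemp. Math. {\bf 457} (2008), 99--111.

\bibitem{BP} R. Boyer and D. Parry, \emph{On the zeros of plane partition polynomials}, Electron. J. Combin. {\bf 18}, no. 2, Paper 30.

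\bibitem{BF} K. Bringmann and A. Folsom, \emph{Quantum Jacobi forms and finite evaluations of unimodal rank generating functions}, Arch. Math. {\bf 107} (2016), 367--378.

\bibitem{BJMR} K. Bringmann, C. Jennings-Shaffer, K. Mahlburg, and R. Rhoades, \emph{Peak positions of strongly unimodal sequences}, Trans. Amer. Math. Soc. {\bf 372} (2019), 7087--7109; arXiv:1806.03217.

\bibitem{BOPR} J. Bryson, K. Ono, S. Pitman, and R. Rhoades, \emph{Unimodal sequences and quantum and mock modular forms}, Proc. Natl. Acad.ents Sci. USA {\bf 109} (2012), 16063--16067.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. {\bf 53}, 2004.

\bibitem{Rh} R. Rhoades, \emph{Asymptotics for the number of strongly unimodal sequences}, Int. Math. Res. Not. (2014), 700--719.

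\bibitem{So} A. Sokal, \emph{Chromatic roots are dense in the whole complex plane}, Combin. Probab. Comput. {\bf 13} (2004), 221--261.

\bibitem{Zang} W. J. T. Zang, \emph{Unimodality of the rank on strongly unimodal sequences}, arXiv:2407.18186.

\bibitem{Zhou} N. H. Zhou, \emph{On the distribution of rank statistic for strongly concave compositions}, arXiv:1810.12493.

\bibitem{Zw1} S. Zwegers, \emph{Mock theta functions}, Ph.D. thesis, Universiteit Utrecht, 2002.

\bibitem{Zw2} S. Zwegers, \emph{Multivariable Appell functions and nonholomorphic Jacobi forms}, Res. Math. Sci. {\bf 6} (2019), Paper 16.

\end{thebibliography}
\end{document}
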